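\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ep}{\epsilon}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On fundamental groups of positive Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Kapovitch and Wilking, the fundamental group of a closed manifold of positive Ricci curvature has a nilpotent subgroup whose index is bounded in terms of the dimension.
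Bru\`e, Naber and Semola showed that ``nilpotent'' cannot be replaced by ``abelian''.
We prove that it cannot be replaced even for Einstein metrics, already in dimension five.
The examples are obtained by gluing Schwarzschild and Taub-NUT bubbles into a collapsed torus bundle over the three-sphere.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(M^n,g)$ be a closed connected Riemannian manifold satisfying the Einstein equation
\begin{equation}\label{eq_main}
\Ric_g=(n-1)g.
\end{equation}
Its fundamental group is finite by Myers' theorem. This paper answers the following question about it:
\begin{equation}\label{eq_question}
\text{Does $\pi_1(M)$ have an abelian subgroup of index at most a constant $C(n)$?}
\end{equation}

For spherical space forms, the affirmative answer is Jordan's theorem on finite linear groups.
Fukaya-Yamaguchi \cite{FY} conjectured the same conclusion for all closed manifolds of nonnegative sectional curvature.
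Under the weaker assumption $\Ric\ge0$, Kapovitch-Wilking \cite{KW} found a \emph{nilpotent} subgroup of index at most $C(n)$, and Pan-Rong \cite{PR} conjectured that it can be taken abelian.
The latter conjecture was disproved by Bru\`e-Naber-Semola \cite{BNS}.
They constructed four-manifolds of positive Ricci curvature on which large finite nilpotent groups act with fixed points, and then passed to bundles of dimension at least nine to make the actions free.

\medskip
The construction in \cite{BNS} relies on the flexibility of the inequality $\Ric>0$, which equation \eqref{eq_main} does not share.
In fact, the answer to \eqref{eq_question} is affirmative for the main classical sources of Einstein metrics.
Jordan's theorem bounds the index for all quotients of any fixed Einstein manifold.
Positive K\"ahler-Einstein manifolds are simply connected \cite{Ko}.
Sasaki-Einstein manifolds are links of klt singularities, for which the bound is a theorem of Braun-Filipazzi-Moraga-Svaldi \cite{BFMS}.
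We know of no earlier counterexample satisfying \eqref{eq_main} in any dimension.

\medskip
For an integer $k\ge2$, consider the two-step nilpotent group of order $k^3$
\[G_k=\big\langle a,b \ \big|\ a^k=b^k=[a,b],\ a^{k^2}=1\big\rangle.\]
Each of its abelian subgroups has index at least $k$. Our main result reads as follows.

\begin{thm}\label{thm_1}
For every sufficiently large $k$, there is a closed five-dimensional Riemannian manifold with $\Ric_g=4g$ whose fundamental group is isomorphic to $G_k$.
\end{thm}

\noindent Taking products, we settle the question in almost all dimensions.

\begin{thm}\label{thm_2}
Let $n=5$ or $n\ge7$. For every $C>0$, there is a closed $n$-manifold satisfying \eqref{eq_main} whose fundamental group has no abelian subgroup of index less than $C$.
\end{thm}

\noindent In particular, the Pan-Rong conjecture also fails in dimensions $5$, $7$ and $8$, below the range of \cite{BNS}.
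We do not decide \eqref{eq_question} for $n=4$ or $n=6$.

\medskip
The universal covers of our examples look like $T^2$-bundles over $S^3$ with fibers of size $k^{-2}$. They contain two kinds of bubbles.
There are $4k$ Taub-NUT bubbles along a Hopf link, which twist the bundle so that two commuting rotations of $S^3$ lift to non-commuting maps.
This Gibbons-Hawking mechanism is taken from \cite{BNS}.
We use two circles that degenerate at different places, which allows the group to act freely without any further bundle construction.
There are also $2k^2$ Schwarzschild bubbles on the Clifford torus.
They are needed because a collapsed torus direction has almost no Ricci curvature by itself.
Collectively they act as a thin shell of matter, across which two explicit Einstein metrics are joined by the condition of Israel \cite{Is1}.

We solve \eqref{eq_main} by a Lyapunov-Schmidt reduction.
The symmetries balance all the individual bubbles, and only four equations attached to the shell remain.
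One of them comes from the gauge, and we handle it by first looking for a Ricci soliton and then proving that the soliton is trivial.
The arrangement of the shell and the treatment of its cokernel are modelled on the doubling of the Clifford torus by Kapouleas-Yang \cite{KY}.
For related gluing constructions, see Anderson \cite{An} (toral black hole metrics), Foscolo \cite{Fo} (ALF bubbles in a collapsing circle fibration) and Hintz \cite{Hi} (black holes in de Sitter space).

\bigskip\noindent\textbf{Notations.}

\noindent - We write $s=1/k$ and $\ep=s^2$. The integer $k$ is always assumed to be large.

\noindent - The letters $i,j$ denote indices with $\{i,j\}=\{1,2\}$.

\noindent - $\eta$ is a smooth cut-off function with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.

\noindent - $\Delta=\dv\nabla$, while the Lichnerowicz Laplacian $\Delta_L$ has leading term $\nabla^*\nabla$. The Lie derivative is denoted by $\ml$.

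\noindent - Constants $C,c>0$ are independent of $k$ and of the parameter $\xi$ introduced in Section \ref{sec_setting}.

\section{Preliminaries}
\subsection{Linearization of the Ricci tensor}
Set $Bh=\dv h-\frac12d\tr h$ for a symmetric 2-tensor $h$, and identify vector fields with 1-forms.
We use the standard identities (see \cite{Be})
\begin{equation}\label{eq_ric}
\Ric'(h)=\tfrac12\Delta_Lh+\tfrac12\ml_{Bh}g,\qquad B\Ric=0,\qquad B(\ml_Yg)=-\nabla^*\nabla Y+\Ric(Y).
\end{equation}
On a Ricci-flat manifold, $B\Delta_L=\nabla^*\nabla B$.
Moreover, a function or 1-form annihilated by $\nabla^*\nabla$ has subharmonic norm, so on a complete noncompact manifold it vanishes if it tends to zero at infinity.

\subsection{The bubbles and their nondegeneracy}
Let $X\in\mr^3$. The Riemannian Schwarzschild metric of mass $m>0$ is
\[\Big(1+\frac m{2|X|}\Big)^4dX^2+\Big(\frac{2|X|-m}{2|X|+m}\Big)^2d\tau^2,\qquad |X|\ge\frac m2,\quad \tau\in\mr/8\pi m\mz.\]
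It is a complete Ricci-flat metric on $\mr^2\times S^2$. The sphere $|X|=m/2$, where the circle degenerates, is called the bolt.
The Taub-NUT metric \cite{GH} is
\[H\,dX^2+H^{-1}n^2,\qquad H=1+\frac{l}{2|X|},\quad dn=\pm*dH,\]
where $l>0$ and $n/l$ is a connection form on the Hopf bundle over $\mr^3\setminus\{0\}$.
It extends to a complete hyperk\"ahler metric on $\mr^4$.

The next lemma, whose proof is given in Appendix \ref{sec_app}, shows that suitable symmetries remove the decaying kernel of $\Delta_L$.

\begin{lemma}\label{lem_bubble}
Let $\mathcal B$ be one of the two spaces above. Let $h$ be a symmetric 2-tensor on $\mathcal B\times\mr$, invariant under the circle action and the translations of $\mr$, such that
\[\Delta_Lh=0,\qquad |h|\le C(1+|X|)^{-\delta},\]
where $\delta=3/4$ for the Schwarzschild space and $\delta=1/2$ for the Taub-NUT space.
Assume that $h$ is invariant under a family of isometries covering maps $X\mapsto OX$, where the orthogonal matrices $O$ have no common nonzero fixed vector.
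In the Schwarzschild case the isometries may reverse $\tau$ and the factor $\mr$. In the Taub-NUT case they are required to preserve $n$ and the coordinate of $\mr$.
Then $h=0$.
\end{lemma}

\subsection{The outer metric}\label{subsec_outer}
On $\{re^{ix}:r<\pi/4\}\times\mr^3$, consider the smooth metric
\begin{equation}\label{eq_cap}
\bar g=dr^2+a^2dx^2+b^2g_{\mr^3},\qquad a=\frac{\sin2r}{2\sqrt{\cos2r}},\quad b=\sqrt{\cos2r}.
\end{equation}
With $T=\tan2r$, we have $a'/a=2/T+T$ and $b'/b=-T$.
The curvature operator is diagonal in the coordinate planes.
The sectional curvature is $-2-3T^2$ on the $(r,x)$-plane, $-T^2$ on planes tangent to $\mr^3$, and $2+T^2$ on the mixed planes.
Hence $\Ric_{\bar g}=4\bar g$.

Define $R_0$ by $\tan^22R_0=1/2$.
Since $\tan^2(\pi/5)=5-2\sqrt5>1/2$, we have $5R_0<\pi/2$.
The Laplacian of a radial function $u$ is $u''+4\cot(4r)u'$, so
\begin{equation}\label{eq_barrier}
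\cos5r>0\quad\text{and}\quad\Delta\cos5r\le-25\cos5r\qquad\text{for }r\le R_0.
\end{equation}

\begin{lemma}\label{lem_cap}
Let $h$ be a bounded, $\mr^3$-invariant symmetric 2-tensor on $\{0<r<R_0\}$ which tends to zero as $r\to R_0$.
If $(\Delta_L-8)h=0$, then $h=0$.
The same holds for vector fields and the operator $\nabla^*\nabla-4$.
\end{lemma}
\begin{proof}
The set $\{r=0\}$ has codimension two, so it is removable for bounded solutions.
We have $\Delta_L-8=\nabla^*\nabla-2\mathring R$. In terms of the sectional curvatures $K_{pq}$ of the coordinate planes,
\[\langle\mathring Rh,h\rangle=\sum_{p\ne q}K_{pq}(h_{pp}h_{qq}-h_{pq}^2)\le\Big(\max_p\sum_{q\ne p}|K_{pq}|\Big)|h|^2=(8+6T^2)|h|^2\le11|h|^2.\]
Thus $\Delta|h|\ge-22|h|$ where $h\ne0$. By \eqref{eq_barrier}, the function $|h|/\cos5r$ cannot attain a positive maximum.
For vector fields, $22$ is replaced by $4$.
\end{proof}

We also need a deformation of $\bar g$ as an approximate soliton.
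Let $\varphi(r)$ be the regular solution of $\Delta\varphi=-8\varphi$ with $\varphi(0)=1$.
By \eqref{eq_barrier} it has no zero in $[0,R_0]$. Hence $(\sin(4r)\varphi')'<0$ on $(0,R_0]$, and $\varphi'(R_0)<0$.
Since $\Ric'(\varphi\bar g)=-\frac32\nabla^2\varphi+4\varphi\bar g$, the metric $\bar g_\mu=(1+\mu\varphi)\bar g$ and the function $f_\mu=\frac32\mu\varphi$ satisfy
\begin{equation}\label{eq_soliton}
\Ric_{\bar g_\mu}+\nabla^2f_\mu-4\bar g_\mu=O(\mu^2)
\end{equation}
in every $C^q$ norm on $\{r\le\pi/8\}$.
From now on $r$ denotes arc length for $\bar g_\mu$, and we write
\[\bar g_\mu=dr^2+a_\mu(r)^2dx^2+b_\mu(r)^2g_{\mr^3},\qquad f_\mu=f_\mu(r).\]
These functions are smooth in $\mu$, and
\begin{equation}\label{eq_fprime}
f_\mu\equiv0\ \text{ at }\mu=0,\qquad \pa_\mu f_\mu'(R_0)\big|_{\mu=0}=\tfrac32\varphi'(R_0)\ne0.
\end{equation}

\section{Setting for the problem}\label{sec_setting}
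The construction depends on a parameter $\xi=(\mu,R,\sigma,\gamma)\in\mr^4$ with
\begin{equation}\label{eq_ball}
|\xi-\xi_0|\le s^{1/2},\qquad \xi_0=(0,R_0,2\sqrt2,0).
\end{equation}
We put
\[A=a_\mu(R),\qquad \bar b(r)=\frac{b_\mu(r)}{b_\mu(R)},\qquad L=A\bar b(0),\qquad \ell=2\pi A^2\sigma,\qquad m=\frac{\ep\ell}4.\]

\subsection{The manifolds and their symmetries}\label{subsec_manifold}
Let $x,y\in\mr/2\pi\mz$. Write $S^3$ as the union of the solid tori
\[\Omega_-=\{(re^{ix},y):r\le R\}\quad\text{and}\quad\Omega_+=\{(x,re^{iy}):r\le R\},\]
glued along $\Sigma=\{r=R\}$. Set $t=r-R$ on $\Omega_-$ and $t=R-r$ on $\Omega_+$.
With $I_1=2\pi s\mz$ and $I_2=\pi s+I_1$, we define the finite sets
\[Z_i=\{(x,y)\in\Sigma:x,y\in I_i\},\qquad N_i=\{(0,y)\in\Omega_-:y\in I_i\}\cup\{(x,0)\in\Omega_+:x\in I_i\},\]
and $Z=Z_1\cup Z_2$, $N=N_1\cup N_2$.

Let $\Gamma$ be the finite group generated by
\begin{gather*}
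\alpha:x\mapsto x+2\pi s,\qquad \beta:y\mapsto y+2\pi s,\qquad \kappa:(x,y)\mapsto(x+\pi s,y+\pi s),\\
\iota:x\mapsto-x,\qquad \omega:(t,x,y)\mapsto(-t,y,x).
\end{gather*}
It acts transitively on $Z$ and on $N$.
We let $\Gamma$ act on $\mr^2$ as well: $\alpha$ and $\beta$ act trivially, $\kappa$ exchanges the coordinates, and $\iota$ and $\omega$ act by $-1$.

\medskip\noindent\textbf{The torus bundle.}
By a partition of unity, choose a function $\Psi(u,v)$, defined for $u\ge0$, smooth away from $\{0\}\times2\pi\mz$ and depending smoothly on $L$, with the following properties:
\begin{itemize}
\item $\Psi$ is odd in $v$, $\Psi(u,v+2\pi)=\Psi(u,v)+2\pi$, and $\Psi=v$ for $u\ge1$;
\item $\Psi=\pi Lv/\sqrt{u^2+L^2v^2}$ near $(0,0)$, and $\Psi=\pi$ near $(0,\pi)$;
\item near $\{0\}\times(0,2\pi)$, the function $(\Psi-\pi)/u^2$ is smooth in $(u^2,v)$.
\end{itemize}
Set $F_1=(2\pi)^{-1}dx\wedge d[\Psi(kr,ky)]$ on $\Omega_-$. Extend it to $\Omega_+$ by requiring $\omega^*F_1=-F_1$, and put $F_2=\kappa^*F_1$.
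Then $F_i$ is a smooth closed form on $S^3\setminus N_i$. It has flux $\pm2\pi$ around each point of $N_i$, it vanishes near $N_j$, and
\begin{equation}\label{eq_flux}
F_1=F_2=\frac k{2\pi}\,dx\wedge dy\qquad\text{for }r\ge s.
\end{equation}
Therefore there is a principal $T^2$-bundle $P\to S^3\setminus N$ with a connection $\theta=(\theta_1,\theta_2)$ such that $d\theta_i=F_i$.

The form $(F_1,F_2)$ is $\Gamma$-equivariant and the base is simply connected.
So each element of $\Gamma$ lifts to a diffeomorphism of $P$ which transforms $\theta$ by the corresponding matrix, and the lift is unique up to $T^2$.
Let $\mg$ be the compact group of all these lifts. It contains $T^2$. The word \emph{invariant} will always refer to $\mg$.

On $P$ we introduce
\[G=\ep^2\ell^2(\theta_1^2+\theta_2^2+2\gamma\theta_1\theta_2),\qquad n_i=\ep\ell(\theta_i+\gamma\theta_j),\]
so that $G-n_i^2=\ep^2\ell^2(1-\gamma^2)\theta_j^2$.

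\medskip\noindent\textbf{The Taub-NUT bubbles.}
Near $p\in N_i\cap\Omega_-$, use the coordinates $X=(r\cos x,r\sin x,L(y-y_p))$, and argue symmetrically in $\Omega_+$.
For $|X|\le cs$ we have $F_i=\pm*d(1/(2|X|))$ and $F_j=0$. Define
\[g_p=H\,dX^2+\bar b(0)^2\big(H^{-1}n_i^2+G-n_i^2\big),\qquad \hat g_p=dX^2+\bar b(0)^2G,\qquad H=1+\frac{\ep\ell\bar b(0)}{2|X|}.\]
Since $\theta_j$ is closed here, $g_p$ is locally the product of a Taub-NUT metric and a line.
It extends smoothly when we add over $p$ the quotient of $T^2$ by its $i$-th circle.

\medskip\noindent\textbf{The Schwarzschild bubbles.}
Near $p\in Z_i$, use $X=(t,A(x-x_p),A(y-y_p))$ and the radial gauge
\[\theta_q=d\tau_q+\frac k{4\pi}\big((x-x_p)\,dy-(y-y_p)\,dx\big),\qquad q=1,2.\]
Let $G'$ and $n_i'$ be obtained from $G$ and $n_i$ by replacing $\theta$ with $d\tau$. Define
\begin{align*}
g_p&=\Big(1+\frac m{2|X|}\Big)^4dX^2+\Big(\frac{2|X|-m}{2|X|+m}\Big)^2n_i'^2+G'-n_i'^2,\\
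\hat g_p&=dX^2+G'+\frac{2m}{|X|}\big(dX^2-n_i'^2\big).
\end{align*}
We remove the part of $P$ over $|X|<m/2$ and collapse the $i$-th circle over $|X|=m/2$.
Since $2\pi\ep\ell=8\pi m$, the metric $g_p$ is smooth on the resulting space. It is locally the product of a Schwarzschild metric and a line.

\medskip
Carrying out these operations at all points of $N\cup Z$, we obtain a closed five-manifold $M$.
The group $\mg$ permutes the metrics $g_p$, so it acts smoothly on $M$, compatibly with the projection $M\to S^3$.

\begin{lemma}\label{lem_group}
The manifold $M$ is simply connected, and $\mg$ contains a subgroup isomorphic to $G_k$ which acts freely on $M$.
Every abelian subgroup of $G_k$ has index at least $k$.
\end{lemma}
\begin{proof}
The union of the principal $T^2$-orbits has a complement of codimension at least two, and it is a $T^2$-bundle over a simply connected base.
So $\pi_1(M)$ is generated by the two circles of $T^2$. Each of them has a fixed point, and hence $\pi_1(M)=1$.

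Lifts $\tilde\alpha,\tilde\beta\in\mg$ of $\alpha,\beta$ commute with $T^2$, and their commutator $z$ lies in $T^2$.
By \eqref{eq_flux}, on the universal cover of a torus $\{t=\text{const}\}$ near $\Sigma$ we may write $\theta_q=d\tau_q+\frac k{2\pi}x\,dy$.
Up to translations in $\tau$, the lifts are then
\[\tilde\alpha(x,y,\tau_q)=(x+2\pi s,\,y,\,\tau_q-y),\qquad \tilde\beta(x,y,\tau_q)=(x,\,y+2\pi s,\,\tau_q).\]
Thus $z=(e^{2\pi\sqrt{-1}/k},e^{2\pi\sqrt{-1}/k})^{\pm1}$.
The elements $\tilde\alpha^k$ and $\tilde\beta^k$ lie in the divisible group $T^2$, so we can choose the lifts with $\tilde\alpha^k=\tilde\beta^k=z$.
They generate a central extension of $\mz_k^2$ by $\langle z\rangle\cong\mz_k$.
This group satisfies the relations of $G_k$, and those relations force the order to be at most $k^3$. Hence it is $G_k$.

The only nontrivial isotropy groups of $T^2$ are its two coordinate circles. Therefore $\langle z\rangle$ acts freely.
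Every nontrivial subgroup of the cyclic group $\langle\tilde\alpha\rangle$ of order $k^2$ meets $\langle z\rangle$ nontrivially, so $\langle\tilde\alpha\rangle$ acts freely too. The same is true of $\langle\tilde\beta\rangle$.
Any remaining element covers $\alpha^p\beta^q$ with $p,q\not\equiv0\pmod k$, which has no fixed point in $S^3$.

Finally, the commutator induces the determinant pairing on $\mz_k^2$, which is perfect.
The image of an abelian subgroup is isotropic for this pairing, so it has order at most $k$. This gives the bound on the index.
\end{proof}

\subsection{The approximate solutions}
Let $g_{\rm out}$ be the invariant metric on $P$ given over $\Omega_-$ by
\[g_{\rm out}=dr^2+a_\mu(r)^2dx^2+\bar b(r)^2\big(A^2dy^2+G\big).\]
It is continuous across $\Sigma$, but not $C^1$. Near $\Sigma$, write $dX^2=dt^2+A^2(dx^2+dy^2)$. Then
\[g_{\rm out}=dX^2+G+tJ_0+\tfrac12|t|J+O(t^2),\]
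where $J_0$ and $J$ have constant coefficients in the coframe $(dx,dy,\ep\theta_1,\ep\theta_2)$, and
\begin{equation}\label{eq_jump}
J=-2(\mathfrak a+\mathfrak b)A^2(dx^2+dy^2)-4\mathfrak b\,G,\qquad \mathfrak a=\frac{a_\mu'(R)}{a_\mu(R)},\quad \mathfrak b=\frac{b_\mu'(R)}{b_\mu(R)}.
\end{equation}

Fix an even smooth function $\chi\ge0$ of integral one, supported in $\{1/4\le|t|\le1/2\}$.
Put $\chi_s(t)=s^{-1}\chi(t/s)$ and $\psi_s=\chi_s*|\cdot|$.
Then $\psi_s''=2\chi_s$. The function $\psi_s$ is constant for $|t|\le s/4$ and equals $|t|$ for $|t|\ge s/2$.

On the flat cylinder $(\mr\times\Sigma,dX^2)$, let $U_i$ be the decaying solution of
\begin{equation}\label{eq_green}
\Delta U_i=\sigma\chi_s(t)-8\pi m\sum_{p\in Z_i}\delta_p.
\end{equation}
It is found by Fourier series on $\Sigma$. Indeed $4\pi^2A^2\sigma=8\pi mk^2$, so its zero mode is $\frac\sigma2(\psi_s-|t|)$.
By scaling, $U_i=s\,\hat U_i(kt,kx,ky)$, where $\hat U_i$ is independent of $k$ and decays exponentially in its first variable.
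In particular, $U_i=2m/|X|+O(s)$ near $p\in Z_i$.

Now set
\begin{align*}
g_1&=g_{\rm out}+\eta\Big(\frac{|t|}s\Big)\Big(dX^2+G+tJ_0+\tfrac12\psi_sJ-g_{\rm out}\Big)+\eta(10|t|)\sum_{i=1}^2U_i\,(dX^2-n_i^2),\\
f&=f_\mu(r)+\eta\Big(\frac{|t|}s\Big)\Big(f_\mu(R)-f_\mu'(R)\psi_s-f_\mu(r)\Big).
\end{align*}
Fix a small constant $c_0>0$ and a large constant $C_0$. Our approximate solution is $g_0=g_1$ away from $N\cup Z$, and
\[g_0=g_1+\eta\Big(\frac{|X|}{c_0s}\Big)(g_p-\hat g_p)-\eta\Big(\frac{|X|}{C_0\ep}\Big)(g_1-\hat g_p)\qquad\text{near }p\in N\cup Z.\]
Since $g_0=g_p$ for $|X|\le C_0\ep$, it is a smooth invariant metric on $M$.
The function $f$ is constant near the bolts, so it is smooth and invariant as well. We put $Y_0=\nabla_{g_0}f$.

\subsection{The function spaces}
Measuring distances in $S^3$ by the quotient metric of $g_{\rm out}$, we define on $M$
\[\rho=\ep+\dist(\cdot,N\cup Z),\qquad \rho_Z=\ep+\dist(\cdot,Z),\qquad w=\Big(\frac\ep{\rho_Z}\Big)^{3/4}+\rho_Z^{3/4}.\]
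Then $cs^{3/4}\le w\le C$, and $w$ is comparable to $1$ near the cores $\{r=0\}$.
For a tensor $S$, the notation $S=O(\phi)$ means from now on that $\rho^q|\nabla^qS|\le C_q\phi$ for all $q\ge0$.

Let us describe $g_0$ at the scale $\rho$.
Where $\rho\le C\ep$, the metric $\ep^{-2}g_0$ differs from the rescaled bubble $\ep^{-2}g_p$ by $O(s)$.
Elsewhere we trivialize $P$ in a radial gauge over a ball of radius $c\rho$, and unwrap the torus.
The curvature $\ep F_i$ is $O(s)$ near $\Sigma$, and it is $O(\ep\rho^{-2}+s\rho^{-1})$ everywhere.
Consequently, in such a chart, $g_0$ differs from a flat metric, and the coframe $(dX,\ep\theta)$ from a parallel coframe, by
\begin{equation}\label{eq_flat}
O(\ep/\rho+s+\rho)\ \text{ near }\Sigma,\qquad O(\ep/\rho+s+\rho^2)\ \text{ near the cores}.
\end{equation}
On compact subsets of $\{0<r<R_0\}$, the unwrapped metrics converge smoothly to \eqref{eq_cap} as $k\to\infty$.
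Thus all these charts, rescaled by $\rho$, have uniformly bounded geometry.

For an invariant tensor $S$, let $|S|_q(p)$ be its scale-invariant $C^{q,1/2}$ norm in the chart at $p$. We set
\[\|h\|_2=\sup_Mw^{-1}|h|_2,\qquad \|E\|_0=\sup_M\rho^2w^{-1}|E|_0.\]
The Schauder estimate gives, uniformly in $k$,
\begin{equation}\label{eq_schauder}
\|h\|_2\le C\Big(\sup_Mw^{-1}|h|+\|(\Delta_L-8)h\|_0\Big),
\end{equation}
and likewise for $\nabla^*\nabla-4$ on vector fields. By \eqref{eq_ball} and \eqref{eq_fprime}, we also have
\begin{equation}\label{eq_Y}
Y_0=O(s^{1/2}).
\end{equation}

Consider tensors with constant coefficients in the coframe $(dt,dx,dy,\ep\theta_1,\ep\theta_2)$ near $\Sigma$.
Testing with $\iota$, $\omega\iota\omega$, $\omega$ and $\kappa$, we see that no nonzero vector field of this type is invariant, and that the invariant symmetric 2-tensors of this type form the space
\[\mc=\text{Span}\big\{dt^2,\ dx^2+dy^2,\ \ep^2(\theta_1^2+\theta_2^2),\ \ep^2\theta_1\theta_2\big\}.\]
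We identify $\mc$ with $\mr^4$ by this basis.
For $\lambda\in\mc$, the tensor $\chi_s\lambda$ is smooth on $M$, and $\|\chi_s\lambda\|_0$ is comparable to $s^{1/4}|\lambda|$.
Let $\mathcal K^\perp$ be the space of invariant $C^{2,1/2}$ symmetric 2-tensors that are $L^2(g_0)$-orthogonal to all such $\chi_s\lambda$.

Following DeTurck \cite{De}, let $W(g)$ be the $g$-trace of the tensor $\nabla^g-\nabla^{g_0}$, and put
\[\Phi(g)=\Ric_g+\tfrac12\ml_{Y_0-W(g)}\,g-4g.\]
The intermediate problem is to find $h\in\mathcal K^\perp$ and $\lambda\in\mc$ such that
\begin{equation}\label{eq_inter}
\Phi(g_0+h)=\chi_s\lambda.
\end{equation}

\section{Solvability of the intermediate problem}
\subsection{Estimates for the error}
The error $\Phi(g_0)=\Ric_{g_0}+\nabla^2f-4g_0$ has a principal part concentrated on the shell. It is described by
\begin{equation}\label{eq_Lambda}
\Lambda(\xi)=-\tfrac12\Big[J+\big(\tr J+4f_\mu'(R)\big)dt^2+\sigma\big(2\,dX^2-n_1^2-n_2^2\big)\Big]\in\mc,
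\end{equation}
where the trace is taken with respect to $dX^2+G$.
As a map into $\mr^4$, $\Lambda$ is smooth and independent of $k$.

\begin{lemma}\label{lem_error}
We have $\|\Phi(g_0)-\chi_s\Lambda(\xi)\|_0\le Cs$.
\end{lemma}
\begin{proof}
We must show that $E=\rho^2(\Phi(g_0)-\chi_s\Lambda)$ is $O(sw)$. We divide $M$ into three regions.

\medskip\noindent\textsc{Step 1: $|t|\le3s$.}
Take a radial gauge over a ball of radius comparable to $s$, and let $g_\flat=dX^2+G'$ be the corresponding flat metric.
Since $\ep(\theta-d\tau)=O(s^2)$, we have
\[g_1-g_\flat=tJ_0+\tfrac12\psi_sJ+\sum_iU_i\,(dX^2-n_i'^2)+O(s^2),\]
where $\theta$ is replaced by $d\tau$ in $J_0$ and $J$.
We compute the linearized Ricci tensor at $g_\flat$ by \eqref{eq_ric}.
The first term contributes nothing, and the second contributes $-\frac12\chi_s(J+(\tr J)dt^2)$.
The tensor $U_i(dX^2-n_i'^2)$ has divergence $dU_i$ and trace $2U_i$, so it is annihilated by $B$.
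By \eqref{eq_green}, it contributes $-\frac12\sigma\chi_s(dX^2-n_i'^2)$.
Also, $\nabla^2f=-2f_\mu'(R)\chi_sdt^2+O(s^2\rho^{-2})$. Adding up, we get
\begin{equation}\label{eq_linear}
\Ric'_{g_\flat}(g_1-g_\flat)+\nabla^2f=\chi_s\Lambda+O(s^2\rho^{-2}).
\end{equation}

At distance at least $c_0s$ from $Z$, we have $g_1-g_\flat=O(s)$ and $g_0-g_1=O(s^2)$. So $E=O(s^2)$ there.

For $|X|\le c_0s$ near $p\in Z$, the function $\chi_s$ vanishes, $f$ is constant, and
\[g_0=g_p+\big(1-\eta(|X|/C_0\ep)\big)e,\qquad e=g_1-\hat g_p=O(s).\]
Since $g_p$ is Ricci-flat, $E=O(s)$ for $|X|\le2C_0\ep$, where $w\ge c$.
For $|X|\ge2C_0\ep$, we use $g_p-g_\flat=O(\ep/\rho)$ and $\Ric'_{g_\flat}(\hat g_p-g_\flat)=0$.
Together with \eqref{eq_linear}, they give $E=O(s^2+s\ep/\rho)$.
In all these cases $E=O(sw)$.

\medskip\noindent\textsc{Step 2: $|t|\ge3s$ and $r\ge s$.}
By \eqref{eq_flux}, $g_{\rm out}$ differs in our charts from a metric isometric to $\bar g_\mu$ by $O(s\rho/r)$.
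Hence, by \eqref{eq_soliton}, it contributes $O(s\rho/r+\mu^2\rho^2)=O(sw)$ to $E$.
The terms containing $U_i$ are $O(se^{-c|t|/s})$ and solve the flat linearized equation, apart from the exponentially small effect of the cut-off.
Since $g_{\rm out}$ is $O(|t|)$-close to the flat metric, they contribute $O(s|t|e^{-c|t|/s})=O(s^2)$.

\medskip\noindent\textsc{Step 3: $r\le s$.}
Here $\rho\le Cs$ and $w\ge c$.
For $|X|\le c_0s$ near $p\in N$, the metric $g_0$ differs from the Ricci-flat metric $g_p$ by $O(\rho^2)$.
In the rest of the region, it differs from a flat metric by $O(s)$, in view of \eqref{eq_flat}.
Finally, $\rho^2(\nabla^2f-4g_0)=O(s^2)$. So $E=O(s)$.
\end{proof}

\subsection{Linear theory}
All operators in this subsection are those of $g_0$.

\begin{lemma}\label{lem_linear}
(i) If $h\in\mathcal K^\perp$ and $\lambda\in\mc$ satisfy
\begin{equation}\label{eq_lin}
(\Delta_L-8)h=E+\chi_s\lambda,
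\end{equation}
then $\|h\|_2+s^{1/4}|\lambda|\le C(\log k)^2\|E\|_0$.

\noindent(ii) Every invariant $C^{2,1/2}$ vector field $Y$ satisfies $\|Y\|_2\le C(\log k)^2\|(\nabla^*\nabla-4)Y\|_0$.
\end{lemma}
\begin{proof}
Suppose that (i) fails. Then, along a sequence $k\to\infty$, there are solutions with
\[\|h\|_2+s^{1/4}|\lambda|=1,\qquad (\log k)^2\|E\|_0\to0.\]
We show that $s^{1/4}\lambda\to0$ and $\sup|h|/w\to0$, which contradicts \eqref{eq_schauder}.
We pass to subsequences freely, and note that $\xi\to\xi_0$.
Outside the bubbles, we regard $h$ as the matrix of its components in the coframe formed by a coframe of the base and $\ep\theta$. This matrix is a function on the base.

\medskip\noindent\textsc{Step 1: the scale $s$ at the shell.}
Rescale lengths by $k$. By \eqref{eq_flat}, $s^{-3/4}h$ converges locally in $C^2$ to a function $h_\infty$ on $\mr\times\mr^2$ minus two lattices.
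It is doubly periodic and satisfies
\[-\Delta h_\infty=\chi(t)\lambda_\infty,\qquad \lambda_\infty=\lim s^{1/4}\lambda.\]
It is bounded by $C|X|^{-3/4}$ near each puncture, so the singularities are removable.
It is also bounded by $C|t|^{3/4}$ for large $|t|$.

The average of $h_\infty$ over a period is affine for $|t|\ge1$. By the growth bound, its slope vanishes at both ends. Hence $\lambda_\infty=0$.
The nonzero Fourier modes vanish by the same bound, so $h_\infty$ is constant.
By invariance it belongs to $\mc$, and the condition $h\in\mathcal K^\perp$ forces $h_\infty=0$.

\medskip\noindent\textsc{Step 2: the other small scales at the shell.}
Suppose that $|h|\ge cw$ at points $p_k$ with $\rho_Z(p_k)\to0$.
Rescale lengths by $1/\rho_Z(p_k)$ and divide $h$ by $w(p_k)$. We obtain a nonzero limit $h_\infty$.
Step 1 excludes the case where $\rho_Z(p_k)$ is comparable to $s$. Three cases remain.
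\begin{itemize}
\item If $\rho_Z(p_k)\le C\ep$, then $h_\infty$ solves $\Delta_Lh_\infty=0$ on the product of a Schwarzschild space and a line, and it decays like $|X|^{-3/4}$.
We may assume that the bubble is the one at $x=y=0$.
It is fixed by $\iota$, $\omega\iota\omega$ and $\omega$, which have no common nonzero fixed vector in $\mr^3$. So $h_\infty=0$ by Lemma \ref{lem_bubble}.
\item If $\ep\ll\rho_Z(p_k)\ll s$, then $h_\infty$ is harmonic on $\mr^3\setminus\{0\}$ and bounded by $C|X|^{-3/4}$. So it vanishes.
\item If $s\ll\rho_Z(p_k)\ll1$, then $h_\infty$ is harmonic on a half-space and bounded by $C|t|^{3/4}$.
The periods in $x$ and $y$ tend to zero, so $h_\infty$ is an affine function of $t$. Again it vanishes.
\end{itemize}
Each case is a contradiction.

\medskip\noindent\textsc{Step 3: the outer region.}
Without rescaling, $h$ converges on $\{0<r<R_0\}$ to a solution of $(\Delta_L-8)h_\infty=0$ for the metric \eqref{eq_cap}.
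The limit is $\mr^3$-invariant and bounded by $C(R_0-r)^{3/4}$. It vanishes by Lemma \ref{lem_cap}.

\medskip\noindent\textsc{Step 4: the cores.}
Fix a small $r_1>0$, and give the solid torus $\{r\le r_1\}\subset\Omega_-$ the flat metric $dX^2$.
Let $\tilde h$ be the matrix of $h$ in the coframe $(dX,\ep\theta)$, multiplied by $1-\eta(|X|/C_0\ep)$ near each point of $N$.
By \eqref{eq_flat} and $\|h\|_2\le1$,
\[|\Delta\tilde h|\le C\big(1+(\|E\|_0+s)\rho^{-2}+\ep\rho^{-3}\big).\]
The Dirichlet Green function of this solid torus is at most $C/\dist$, and its integral is at most $r_1^2/4$. We claim that, at any point $p$,
\begin{equation}\label{eq_pot}
\int\frac{\rho^{-2}}{\dist(p,\cdot)}\le C(\log k)^2,\qquad \int\frac{\ep\rho^{-3}}{\dist(p,\cdot)}\le C\Big(\frac\ep{\rho(p)}\Big)^{1/2}+Cs^{1/2}\log k.
\end{equation}

Indeed, outside the balls of radius $s$ about $N$, the function $\rho$ is comparable to $r+s$.
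Integrating first along the core, we bound this part of the first integral by $C(\log k)^2$.
This part of the second integral is at most $Cs(\log k)^2$, because $\ep/\rho\le s$ there.
The boundedly many balls nearest to $p$ contribute at most $C\log k$ and $C(\ep/\rho(p))^{1/2}$, respectively.
For the latter bound we use $\ep\rho^{-3}\le\ep^{1/2}\rho^{-5/2}$.
A ball at distance about $qs$ from $p$ contributes at most $C/q$ and $Cs^{1/2}/q$, respectively. Summing over $q\le Ck$ proves \eqref{eq_pot}.

By Step 3, $\tilde h\to0$ on $\{r=r_1\}$. Thus Green's formula yields
\begin{equation}\label{eq_core}
|h|\le o(1)+Cr_1^2+C(\ep/\rho)^{1/2}\qquad\text{for }r\le r_1,
\end{equation}
with $C$ independent of $r_1$.
Now rescale lengths by $\ep^{-1}$ at the point of $N\cap\Omega_-$ with $y=0$.
The limit of $h$ solves $\Delta_Lh_\infty=0$ on the product of a Taub-NUT space and a line.
Since $r_1$ is arbitrary, \eqref{eq_core} shows that it decays like $|X|^{-1/2}$.
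The maps $\alpha^{\lfloor k/2\rfloor}$ and $(x,y)\mapsto(-x,-y)$ fix the point, and their lifts preserve $\theta$.
They converge to half-turns about two perpendicular axes. Hence $h_\infty=0$ by Lemma \ref{lem_bubble}.

Combining this with \eqref{eq_core} and the transitivity of $\Gamma$ on $N$, we find that $|h|\le o(1)+Cr_1^2$ on $\{r\le r_1\}$.
Together with Steps 1--3, this gives $\sup|h|/w\to0$ and proves (i).

\medskip
The proof of (ii) follows the same four steps, without $\lambda$.
In Step 1, the constant limit vanishes because there is no nonzero invariant constant vector field.
On the bubbles, the limit is a decaying solution of $\nabla^*\nabla Y_\infty=0$, so it vanishes by the maximum principle.
\end{proof}

\noindent The operator $\Delta_L-8$ is elliptic and self-adjoint on the closed manifold $M$, and it commutes with $\mg$.
So the map $(h,\lambda)\mapsto(\Delta_L-8)h-\chi_s\lambda$, from $\mathcal K^\perp\times\mc$ to invariant $C^{0,1/2}$ tensors, is Fredholm of index zero.
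By Lemma \ref{lem_linear}, equation \eqref{eq_lin} has a unique solution for every invariant $E$.

\subsection{The nonlinear problem}
\begin{prop}\label{prop_inter}
For each $\xi$ satisfying \eqref{eq_ball}, problem \eqref{eq_inter} has a unique solution $(h,\lambda)=(h_\xi,\lambda(\xi))$ with $\|h\|_2\le s^{1/2}$.
The tensor $h_\xi$ is smooth, the map $\xi\mapsto\lambda(\xi)$ is continuous, and
\begin{equation}\label{eq_size}
\|h_\xi\|_2\le Cs(\log k)^2,\qquad |\lambda(\xi)-\Lambda(\xi)|\le Cs^{3/4}(\log k)^2.
\end{equation}
\end{prop}
\begin{proof}
The linearization of $W$ at $g_0$ is $B$. So \eqref{eq_ric} gives
\[\Phi(g_0+h)=\Phi(g_0)+\tfrac12(\Delta_L-8)h+\tfrac12\ml_{Y_0}h+Q(h),\]
where $Q$ is at least quadratic.
The charts have uniformly bounded geometry and $w\le C$. Hence, for small $h$ and $h'$,
\[\|Q(h)-Q(h')\|_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2.\]
Also, $\|\ml_{Y_0}h\|_0\le Cs^{1/2}\|h\|_2$ by \eqref{eq_Y}. We rewrite \eqref{eq_inter} as
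\[\tfrac12(\Delta_L-8)h=-\big(\Phi(g_0)-\chi_s\Lambda\big)-\tfrac12\ml_{Y_0}h-Q(h)+\chi_s(\lambda-\Lambda),\]
and invert the left-hand side by means of \eqref{eq_lin}.
By Lemmas \ref{lem_error} and \ref{lem_linear}, the resulting map sends the ball of radius $s^{1/2}$ in $\mathcal K^\perp$ into the ball of radius $Cs(\log k)^2$.
Its Lipschitz constant is at most $Cs^{1/2}(\log k)^2<1$.
This proves existence, uniqueness and \eqref{eq_size}. Smoothness follows from elliptic regularity.

For fixed $k$, the manifolds, the group actions and all the data form a smooth family in $\xi$.
If $\xi_q\to\xi$, then the Arzel\`a-Ascoli theorem shows that the solutions subconverge to a solution for $\xi$ with $\|h\|_2\le s^{1/2}$.
By uniqueness, $\lambda(\xi_q)\to\lambda(\xi)$.
\end{proof}

\section{Finite dimensional reduction}
When $\lambda(\xi)=0$, the metric $g_0+h_\xi$ is a shrinking Ricci soliton. We now check that its vector field vanishes.

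\begin{prop}\label{prop_red}
If $\lambda(\xi)=0$, then the invariant metric $g=g_0+h_\xi$ satisfies $\Ric_g=4g$.
\end{prop}
\begin{proof}
The invariant vector field $Y=Y_0-W(g)$ satisfies $\Ric_g-4g=-\frac12\ml_Yg$.
By \eqref{eq_Y} and \eqref{eq_size}, it follows that $\rho^2|\Ric_g-4g|_0\le Cs^{1/2}$.
Applying the operator $B$ of the metric $g$ and using \eqref{eq_ric}, we obtain $(\nabla^*\nabla)_gY=\Ric_g(Y)$. Hence
\[\big((\nabla^*\nabla)_{g_0}-4\big)Y=\big((\nabla^*\nabla)_{g_0}-(\nabla^*\nabla)_g\big)Y+\big(\Ric_g(Y)-4Y\big).\]
The $\|\cdot\|_0$-norm of the right-hand side is at most $Cs^{1/2}\|Y\|_2$.
Lemma \ref{lem_linear} (ii) now gives $\|Y\|_2\le Cs^{1/2}(\log k)^2\|Y\|_2$, so $Y=0$.
\end{proof}

\section{The reduced equation}
By \eqref{eq_size}, the equation $\lambda(\xi)=0$ is a small perturbation of $\Lambda(\xi)=0$, which is the junction condition at the shell.

\begin{lemma}\label{lem_junction}
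We have $\Lambda(\xi_0)=0$, and $D\Lambda(\xi_0)$ is invertible.
\end{lemma}
\begin{proof}
By \eqref{eq_jump}, $\tr J=-4\mathfrak a-12\mathfrak b$.
Relative to $G$, the form $n_1^2+n_2^2$ has the eigenvalues $1\pm\gamma$, in the directions $(1,\pm1)$ of the fiber.
Therefore the eigenvalues of $-2\Lambda$ relative to $dX^2+G$ are
\[\begin{array}{ll}
-4(\mathfrak a+5\mathfrak b)+2(\sigma+4\mathfrak b)+4f_\mu'(R)&\text{in the direction of }t,\\[2pt]
-2(\mathfrak a+5\mathfrak b)+2(\sigma+4\mathfrak b)&\text{in the directions of }x\text{ and }y,\\[2pt]
-(\sigma+4\mathfrak b)\mp\sigma\gamma&\text{in the two directions of the fiber}.
\end{array}\]
So $\Lambda$ is an invertible matrix, depending smoothly on $\xi$, applied to the vector
\[\big(f_\mu'(R),\ \mathfrak a+5\mathfrak b,\ \sigma+4\mathfrak b,\ \sigma\gamma\big).\]
For $\mu=0$ and $T=\tan2R$, this vector equals $(0,\,2/T-4T,\,\sigma-4T,\,\sigma\gamma)$. It vanishes at $\xi_0$, where $T=1/\sqrt2$.
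Its Jacobian matrix with respect to $(\mu,R,\sigma,\gamma)$ at $\xi_0$ is triangular.
The diagonal entries are $\frac32\varphi'(R_0)$, $-24$, $1$ and $2\sqrt2$, and none is zero by \eqref{eq_fprime}.
\end{proof}

\section{Proofs of Theorems \ref{thm_1} and \ref{thm_2} and some remarks}
\begin{proof}[Proof of Theorem \ref{thm_1}]
On the ball \eqref{eq_ball}, consider the continuous map
\[\xi\mapsto\xi-D\Lambda(\xi_0)^{-1}\lambda(\xi).\]
By Lemma \ref{lem_junction} and \eqref{eq_size}, its values lie within distance $Cs+Cs^{3/4}(\log k)^2<s^{1/2}$ of $\xi_0$.
Brouwer's theorem provides a fixed point, at which $\lambda(\xi)=0$.
By Proposition \ref{prop_red}, $M$ then carries an invariant metric with $\Ric_g=4g$.
By Lemma \ref{lem_group}, the quotient $M/G_k$ is a closed Einstein manifold with fundamental group $G_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_2}]
For $n=5$, take $k\ge C$ in Theorem \ref{thm_1} and use the index bound in Lemma \ref{lem_group}.
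For $n\ge7$, multiply this example by the round sphere $S^{n-5}$ with Einstein constant $4$, and rescale.
The fundamental group is unchanged.
\end{proof}

We end with three comments.

First, the universal covers themselves collapse, with volume of order $k^{-4}$.
Their sectional curvatures are unbounded in both directions, so they have no bearing on the conjecture of Fukaya and Yamaguchi.

Second, the center of $G_k$ acts freely only because the fiber has two circles, which leaves dimension four out of reach.
It seems plausible that three circles would give examples in dimension six. The shell is then less symmetric and more reduced equations appear, and we have not carried this out.

Third, the groups $G_k$ are two-step nilpotent.
It would be interesting to know whether higher steps are needed in the theorem of Kapovitch and Wilking for solutions of \eqref{eq_main}.

\appendix
\section{Proof of Lemma \ref{lem_bubble}}\label{sec_app}
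The components of $h$ involving the factor $\mr$ are decaying harmonic functions and 1-forms on $\mathcal B$, so they vanish.
Thus we may regard $h$ as a tensor on $\mathcal B$.
Interior estimates on the local covers give $|\nabla^qh|\le C_q(1+|X|)^{-\delta-q}$.
Then $\tr h$ and $Bh$ are harmonic and decay, so they vanish too. By \eqref{eq_ric}, $\Ric'(h)=0$.

\medskip\noindent\textbf{The Taub-NUT space.}
Choose the orientation of $\mr^3$ so that $dn=*dH$.
The forms $\omega_q=n\wedge dX_q-H*dX_q$, for $q=1,2,3$, are parallel and span the self-dual forms for a suitable orientation of $\mathcal B$.
A traceless symmetric tensor can be written uniquely as $h=\sum_q\omega_q\circ\zeta_q$ with anti-self-dual forms $\zeta_q$.
Since the $\omega_q$ are parallel, $\Delta_Lh=0$ means that each $\zeta_q$ is annihilated by the Hodge Laplacian.
The 1-form $d^*\zeta_q$ is then harmonic and decays. So it vanishes, and $\zeta_q$ is closed.

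A closed, circle-invariant, anti-self-dual form can be written as $\zeta=n\wedge du+H*du$ for a function $u$ on $\mr^3\setminus\{0\}$.
Its closedness is equivalent to $\Delta(Hu)=0$.
Since $|\zeta|=\sqrt2\,|du|$, where the last norm is Euclidean, $u$ is bounded near $0$ and grows sublinearly.
Hence $Hu$ is a linear combination of $1$ and $1/|X|$, and $\zeta$ is a multiple of the form $\zeta_0$ given by $u=1/H$.

It follows that $h=\sum_qv_q\,\omega_q\circ\zeta_0$ for some $v\in\mr^3$.
The given isometries fix $\zeta_0$ and act on $v$ by the matrices $O$. Therefore $v=0$.

\medskip\noindent\textbf{The Schwarzschild space.}
The following is a linearized form of Israel's uniqueness argument \cite{Is2}; the study of such perturbations goes back to Regge-Wheeler \cite{RW}.
In this part, $r>2m$ denotes the area radius, so that
\[g=V^2d\tau^2+g_3,\qquad g_3=V^{-2}dr^2+r^2g_{S^2},\qquad V^2=1-2m/r.\]
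We split $h$ into its odd and even parts under $\tau\mapsto-\tau$. Both satisfy the same equations and bounds as $h$.

\medskip\noindent\emph{Step 1: The odd part is a Lie derivative.}
It has the form $2V^2d\tau\cdot\nu$, where $\nu$ is a 1-form on $(2m,\infty)\times S^2$.
The linearized vacuum equation gives $d(V^3*d\nu)=0$.
The odd part vanishes on the bolt by circle invariance, so $|\nu|\le C$ and $|d\nu|\le C/V$ near it.
At infinity, $|\nu||d\nu|\le Cr^{-5/2}$.
Integration by parts therefore gives $\int V^3|d\nu|^2=0$.
Thus $\nu=d\phi$, and the odd part equals $\ml_{\phi\pa_\tau}g$.

\medskip\noindent\emph{Step 2: The even part is a Lie derivative.}
It is a variation of the pair $(V,g_3)$ solving the linearization of the static equations $\Delta V=0$ and $V\Ric_{g_3}=\nabla^2V$.
For $u=\log V$ and $\tilde g=V^2g_3$, these equations read $\Delta_{\tilde g}u=0$ and $\Ric_{\tilde g}=2\,du^2$.
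Put $p=|\nabla u|_{\tilde g}$. Bochner's formula for $\tilde g$ yields
\[\Delta_{\tilde g}\,p^{1/2}=p^{5/2}+\tfrac12p^{-3/2}\Big(\tfrac12|\nabla^Tp|^2+p^2|\mathring{\rm II}|^2\Big),\]
where $\nabla^T$ is the gradient along the level sets of $u$ and $\mathring{\rm II}$ is their traceless second fundamental form.
Moreover, $\Delta_{\tilde g}\sinh u=p^2\sinh u$. Consider
\[\Theta=-\frac{p^{1/2}}{\sinh u}=\frac{2|\nabla V|_{g_3}^{1/2}}{1-V^2}.\]
Then $\dv_{\tilde g}(\sinh^2u\,\nabla\Theta)$ is quadratic in $\nabla^Tp$ and $\mathring{\rm II}$.
For the Schwarzschild metric, these two quantities vanish and $\Theta$ is constant.
Hence the first variation $\vartheta$ of $\Theta$ is unchanged when a Lie derivative is added to $h$, and it solves
\[r(r-2m)\,\pa_r^2\vartheta+\Delta_{S^2}\vartheta=0.\]

On the bolt, $V=0$ and $|\nabla V|=1/(4m)$ for every smooth circle-invariant metric. So $\vartheta=0$ at $r=2m$.
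At infinity, $|\vartheta|\le Cr^{1/4}$.
The absolute value of each spherical harmonic coefficient of $\vartheta$ is thus a convex function of $r$ which vanishes at $2m$ and grows sublinearly.
We conclude that $\vartheta=0$.

Add a Lie derivative on $\{r>2m\}$ to make the variation of $V$ and the mixed components $h(\pa_r,TS^2)$ vanish. This only requires integration in $r$.
Then $\vartheta=0$ gives $h(\pa_r,\pa_r)=0$, and the variation equals $r^2q(r)$ for a family $q(r)$ of tensors on $S^2$.
The linearization of $\Delta V=0$ gives $\tr q'=0$, and the Codazzi equation gives $\dv q'=0$.
There are no nonzero transverse traceless tensors on $S^2$, so $q'=0$.
By the Gauss equation, $q$ does not change the curvature of $S^2$ to first order.
Writing $q$ as a Lie derivative plus $\phi\,g_{S^2}$, we get $(\Delta_{S^2}+2)\phi=0$.
Then $\phi\,g_{S^2}=-\nabla^2\phi$ is a Lie derivative as well.

\medskip\noindent\emph{Step 3: Conclusion.}
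We have shown that $h=\ml_Yg$ off the bolt, for a circle-invariant vector field $Y$.
Then $\nabla^2Y$ is a linear expression in ${\rm Rm}\otimes Y$ and $\nabla h$.
Integrating along radial geodesics, we find that $Y$ is bounded near the bolt, and that $|Y|\le Cr$ and $|\nabla Y|\le C$ at infinity.
In the coordinates $(X,\tau)$, it follows that $|\pa^2Y|\le Cr^{-7/4}$.
So $\pa Y$ tends to a constant matrix, which is skew because $h$ decays.
After subtracting a rotation of $\mr^3$, we have $|\pa^qY|\le Cr^{1/4-q}$ for $q\le2$.

Since $Bh=0$, we have $\nabla^*\nabla Y=0$. In particular, $Y$ extends smoothly across the bolt.
At infinity, its components satisfy $|\Delta_{\mr^3}Y|\le Cr^{-11/4}$, so they tend to constants.
Subtracting a multiple of $\pa_\tau$, we may assume that $Y\to v\in\mr^3$.

If one of the given isometries is applied to $Y$, the result differs from $Y$ by a bounded Killing field, that is, by a multiple of $\pa_\tau$.
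Hence $Ov=v$ for all the given matrices, and $v=0$.
The maximum principle gives $Y=0$, and so $h=0$. \qed

\end{document}
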